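# Proof of the area law for free fermions under local projective measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether arbitrarily rare measurements keep the entanglement of a free-fermion chain bounded has been debated for several years. Simulations and replica field theory support a positive answer, but neither controls the limit of large distances. We prove it for hopping fermions whose occupation numbers are measured at random times. For every nonzero rate, the trajectory-averaged entanglement entropy of an interval is bounded uniformly in time, in the length of the interval and in the size of the ring. The bound grows at most polynomially with the mean time between measurements. Hence there is no logarithmic phase, and the logarithmic growth in time seen numerically is a transient. The proof uses no replicas. It combines a balance equation for particle-number fluctuations with a martingale argument showing that fermionic correlations fluctuate on all length scales.

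***Introduction. —*** After a quantum quench, the entanglement entropy (EE) of an isolated chain typically grows linearly in time until it becomes extensive [1]. Local measurements oppose this growth. In interacting circuits the competition produces a transition between volume-law and area-law phases [2].

For free fermions with a conserved particle number, the outcome has been harder to establish. A quasi-particle description suggested that any monitoring destroys the volume law [3], while other studies reported a phase with logarithmic EE at small rates [4]. Coppola, Tirrito, Karevski and Collura [5] simulated projective measurements on a hopping chain prepared in the Néel state. They observed logarithmic growth in time, and inferred from finite-size scaling that only an area law survives in the stationary state.

The strongest support for this conclusion now comes from replica nonlinear sigma models [6–8], corroborated by large simulations [9]. For a small rate $1/\tau$ they predict that the EE saturates at a value of order $\tau^2$, beyond a length exponential in $\tau$. The prediction requires a replica limit and the extrapolation of a perturbative flow to strong coupling, and for large $\tau$ this length is beyond numerical reach.

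On the rigorous side, Fidkowski, Haah and Hastings [10] proved that random free-fermion measurements purify a state in quadratic time. This argues against a volume law but is compatible with a logarithmic phase. Localization has recently been announced for the related two-dimensional Anderson model [11]. That result concerns independent potentials, whereas Born outcomes are correlated, and we do not use it.

Here we prove the area law for the chain of Ref. [5], with Poissonian measurement times. Our main result is that, *for every $0<\tau<\infty$, every even ring size $L$ and every initial state with definite occupation numbers, the average EE of $l$ contiguous sites obeys*

$$\overline{S}_l(t)\le C(\tau)\qquad\text{for all } l \text{ and all } t\ge0. \tag{1}$$

*For $\tau\ge1$ one can take $C(\tau)=C_0\tau^{b_0}$, with absolute constants $C_0,b_0$.* It follows from the bound

$$\sum_{|y-z|\le R/2}\ \sum_{|x-z|\ge R}\overline{|\langle\hat c_y^\dagger\hat c_x\rangle|^2}\le Ce^{-c\sqrt{\ln R}}, \tag{2}$$

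valid for all times, all sites $z$ and all integers $1\le R\le L/4$, with $C,c>0$ depending only on $\tau$. In a logarithmic phase the left side would not vanish at large $R$.

The argument has two parts. Particle conservation limits the rate at which measurements gain information on the charge of a region, which bounds a fourth moment of the correlations. This is a local version of the estimate in Ref. [10]. We then show that the correlations are so uneven that their second moment is much smaller than the fourth would allow. Such multifractality has been studied numerically and by field theory [12]. To prove it we adapt the fractional moments used for localization and directed polymers [13], and the scale-by-scale gain used for harmonic measure [14].

***Protocol. —*** The fermions hop on a ring with Hamiltonian

$$\hat H=-\frac12\sum_x\left(\hat c_x^\dagger\hat c_{x+1}+\hat c_{x+1}^\dagger\hat c_x\right). \tag{3}$$

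Each site $y$ has an independent Poisson clock of rate $\gamma=1/\tau$. When it rings, $\hat n_y$ is measured according to the Born rule; we call this an *event*. This is the limit $dt\to0$ of the protocol of Ref. [5]. Averages over trajectories are denoted by an overline or by $\mathbb E$.

We also need a *local protocol*, with three regions:

- In the *core* $|y|\le5R$, the hopping and the clocks are as above.
- On a disjoint set of *reference* sites, nothing acts.
- Elsewhere, bonds are switched on or off, and sites are measured, at finitely many prescribed times.

For the original protocol the core is the whole ring.

The symbol $\sum_{\rm ev}$ denotes a sum over events. Quantities in the summand refer to the site $y$ of the event and to the state just before it, and $\Delta$ denotes the jump at the event. If $F_y\ge0$ is determined by the past and vanishes outside the core, then

$$\mathbb E\sum_{\rm ev}F_y=\gamma\,\mathbb E\int ds\sum_yF_y. \tag{4}$$

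The positive constants $C,c$ depend only on $\tau$ and may change from line to line. For $\tau\ge1$, each $C$, each $1/c$ and each threshold implicit in the word "large" is at most polynomial in $\tau$. We write $\eta(R)=Ce^{-c\sqrt{\ln R}}$ with the same convention.

***The hopping fermions. —*** The state is always a Slater determinant, described by the projector $P_{xy}=\langle\hat c_y^\dagger\hat c_x\rangle$. For even $L$, the gauge transformation $\hat c_x\to i^x\hat c_x$ makes the hopping imaginary [7]. Between events one then has $\dot P=[K,P]$, where $K$ is real and antisymmetric, with nearest-neighbour entries $\pm1/2$.

For an event at $y$ with outcome $n\in\{0,1\}$, let $e_y$ be the unit vector at $y$ and set

$$p=P_{yy},\qquad\sigma^2=p(1-p),\qquad v=(P-p)e_y,\qquad\xi=\frac{n-p}{\sigma^2}. \tag{5}$$

By Wick's theorem [5], row and column $y$ become $ne_y$, and the other entries become those of $P-\xi vv^T$. We call the new projector $P'$. Events with $\sigma=0$ change nothing and are omitted.

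Thus $P$ stays *real*. In the local protocol we allow any real initial projector. We have $v_y=0$ and $\|v\|^2=\sigma^2$, and over the two outcomes

$$\mathbb E\xi=0,\qquad\mathbb E\xi^2=\sigma^{-2}\ge4,\qquad\xi^2\sigma^2=1+(1-2p)\xi. \tag{6}$$

For a function $0\le h\le1$, also viewed as a diagonal matrix, define

$$\begin{aligned}\kappa_y(h)&=\sum_x(h_y-h_x)v_x^2,\\ q_y(h)&=\sum_x(h_y-h_x)^2v_x^2=2h_y\kappa_y(h)-\kappa_y(h^2),\\ k_y(h)&=\sigma^{-2}\big(|\kappa_y(h)|+q_y(h)\big)\le2.\end{aligned} \tag{7}$$

In particular,

$$k_y(h)\le2\sigma^{-2}\sum_xh_xv_x^2\qquad\text{if }h_y=0. \tag{8}$$

We mostly use the *tents* $h_{z,r}(y)=\max(0,1-|y-z|/r)$, with integer centre $z$ and width $r$. They obey $\sum_yh_{z,r}(y)=r$. On a grid of spacing $r$ they form a partition of unity, and if $r'$ divides $r$,

$$h_{x,r}=\sum_{z\in x+r'\mathbb Z}h_{x,r}(z)\,h_{z,r'}. \tag{9}$$

For centres on a grid of spacing $r$ we also have

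$$\sum_zk_y(h_{z,r})\le3\sum_{|z-y|<r}k_y(h_{z,r}). \tag{10}$$

Indeed, let $g$ be the sum of the one or two tents on the right, so that $g_y=1$. By (8), all other tents contribute at most $2\sigma^{-2}\sum_x(1-g_x)v_x^2=2\sigma^{-2}\kappa_y(g)$, and $\kappa_y$ is linear.

***Particle-number fluctuations. —*** A real symmetric matrix $O$ defines the observable $\hat O=\sum O_{xy}\hat c_x^\dagger\hat c_y$. Write $\langle O\rangle={\rm tr}\,OP$, ${\rm Cov}(O,O')={\rm tr}[PO(1-P)O']$ and $V(O)={\rm Cov}(O,O)$. Then

$$V(h)=\sum_yh_y\kappa_y(h)=\frac12\sum_{x,y}(h_x-h_y)^2P_{xy}^2,\qquad\Delta\langle h\rangle=\xi\kappa_y(h). \tag{11}$$

Let $O$ be supported in the interior of the core, and let $\hat O_y$ collect its off-diagonal terms involving $y$. Averaged over outcomes, an event at $y$ maps $\hat O$ to $\hat O-\hat O_y$, and $\hat O^2$ to $(\hat O-\hat O_y)^2+\hat O_y^2$. The averaged generator is therefore $\mathcal LO=[O,K]-2\gamma O^{\rm off}$, where $O^{\rm off}$ is the off-diagonal part. Moreover, $\langle O\rangle-\int\langle\mathcal LO\rangle$ is a martingale. Subtracting the evolutions of $\mathbb E\langle\hat O^2\rangle$ and $\mathbb E\langle O\rangle^2$ gives

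$$\mathbb EV(O)\Big|_s^{s'}=\int_s^{s'}\mathbb E\Big[2\,{\rm Cov}(O,\mathcal LO)+2\gamma\sum_y\langle\hat O_y^2\rangle\Big]-\mathbb E\sum_{\rm ev}(\Delta\langle O\rangle)^2. \tag{12}$$

Call $0\le h\le1$ a *profile of width $r$* if it vanishes outside $2r$ contiguous sites well inside the core, and $\sum_y|h_{y+1}-2h_y+h_{y-1}|\le30/r$. Tents and their squares are profiles. Define the current $j=[h,K]$ and the *corrected charge* $O=h+\tau j/2$. Then $\mathcal LO=\tau[j,K]/2$, where

$$[j,K]_{xz}=\sum_yK_{xy}K_{yz}(h_x-2h_y+h_z).$$

Thus $\mathcal LO$ has trace norm at most $C/r$. The matrices $j$ and $\mathcal Lj$ have at most $Cr$ nonzero entries, each of size at most $C/r$. So the integrand in (12) is at most $C/r$, both for $O$ and for $j$. With $\mathcal V(s)=\mathbb EV(O)|_s$,

$$\mathcal V(s')+\mathbb E\sum_{\rm ev}(\Delta\langle O\rangle)^2\le\mathcal V(s)+C\,\frac{s'-s}{r}. \tag{13}$$

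Since $V(j)\le C/r$, each of $V(h)$ and $V(O)$ is at most twice the other plus $C/r$. Combining (13) with its analogue for $j$ gives

$$\mathbb E\sum_{\rm ev}\frac{\kappa_y(h)^2}{\sigma^2}\le C\,\mathbb EV(h)\big|_s+C\,\frac{1+s'-s}{r}. \tag{14}$$

Large variances decay quickly. The jump $P'-P$ has rank at most two, so $|\Delta\langle j\rangle|\le C/r$. An event at $y$ therefore has $\mathbb E(\Delta\langle O\rangle)^2\ge2\kappa_y^2-C/r^2$. By (11), $\sum_y\kappa_y^2\ge V(h)^2/2r$, where the sum runs over the support of $h$. Equations (4) and (13) and Jensen's inequality now give $d\mathcal V\le(C-c\mathcal V^2)\,ds/r$.

Hence $\mathcal V(s)\le C(1+r/s)$ for any initial state. If the initial occupations are definite, then $\mathcal V(0)\le C/r$ and $\mathcal V\le C$ at all times. Applying (14) to a tent $h$ and to $h^2$, we obtain for any initial state

$$\mathbb EV(h)\big|_s\le C\Big(1+\frac rs\Big),\qquad\mathbb E\sum_{{\rm ev}\in(s,s']}\sigma^2k_y(h)^2\le C\Big(1+\frac rs+\frac{s'-s}{r}\Big). \tag{15}$$

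***Correlation dynamics. —*** Consider the local protocol. Fix a real vector $\zeta$ supported on the reference. The vector $u=P\zeta$ describes the correlations of the chain with the mode $\zeta$. The central estimate of this work is that, *for $2\le T\le R$ and any real initial projector,*

$$\frac1{RT}\int_{T/4}^{T/2}\!ds\sum_{|y|\le R}\mathbb Eu_y^2\le\eta(T)\Bigg[\frac1{RT}\,\mathbb E\sum_{{\rm ev}\in[0,T]}\frac{u_y^4}{\sigma^2}\Bigg]^{1/2}. \tag{16}$$

With a constant in place of $\eta(T)$, this is just (4) and the Cauchy–Schwarz inequality. This section and the next prove the improvement. All tents in them lie within $|y|\le4R$.

Between events $\dot u=Ku$. At an event $u\to\mathcal Tu$, where $\mathcal Ta=a-a_y(e_y+\xi v)$. Set $\Gamma=1-2P$, an orthogonal matrix, and $\Gamma'=1-2P'$. Then

$$\|\mathcal Ta\|^2=\|a\|^2+\xi a_y(\Gamma a)_y,\qquad\Gamma'\mathcal T=\mathcal T\Gamma. \tag{17}$$

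The first identity follows from (6). To check the second, use (6) and $Pv=(1-p)(v+pe_y)$ in the two cases $Pa=a$ and $Pa=0$. In these cases $v\cdot a$ equals $(1-p)a_y$ and $-pa_y$, respectively.

Given a tent $h=h_{x,r}$, put

$$a=hu,\qquad w=\Gamma a,\qquad b=[P,h]w,\qquad X_1=u\cdot hu,\qquad X_2=a\cdot\Gamma a.$$

We have $|X_2|\le\|w\|^2=\|a\|^2\le X_1$ and $\|b\|\le\|w\|$.

At an event $a\to\mathcal Ta-\xi u_yd$, with $d=(h-h_y)v$. This vector obeys $d\cdot v=-\kappa_y$, $d\cdot w=b_y$ and $\|d\|^2=q_y$. Using (6) and (17), we find the exact jumps

$$\Delta X_1=\xi\nu_1-\xi^2u_y^2\kappa_y,\qquad\nu_1(y)=u_yw_y, \tag{18}$$

$$\Delta X_2=\xi\nu_2-2\xi^2\nu_1\kappa_y+\xi^2u_y^2\,d\cdot\Gamma'd,\qquad\nu_2(y)=\tfrac12(a_y^2+w_y^2)-2u_yb_y. \tag{19}$$

We call the terms $\xi\nu_i$ the *noise*. Between events $|\dot X_1|\le\mu/r$ and $|\dot X_2|\le2\mu/r$, where $\mu=\sum_{|y-x|\le r}u_y^2$, because $\|[h,K]\|\le1/r$.

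A *box* is a tent together with a time window. Its *leak* is

$$D=\sum_{\rm ev}u_y^2k_y(h)+\frac1r\int\mu\,ds, \tag{20}$$

where the sum includes all events in the window, however distant. By (18), at any stopping time in the window,

$$\mathbb EX_1\le\mathbb EX_1({\rm start})+\mathbb E(\text{leak accumulated so far}). \tag{21}$$

We now bound the noise in a box with a small leak. Let the box have duration at most $r$, start after time $r/4$, and satisfy $\mathbb EX_1({\rm start})\le2r$. It may be chosen at random, independently of the trajectory.

Fix $M\ge r$. Stop the evolution when $X_1$ exceeds $M$, or when the leak is about to exceed $r$. An event that would bring the leak above $r$ is not performed. This is a valid stopping rule, because the contribution of an event to (20) does not depend on its outcome. By (21), $X_1$ exceeds $M$ with probability at most $3r/M$.

Let a prime on a sum or integral restrict it to the stopped evolution, and define $\psi_\ell(\nu)=\min\big(\nu^2/(\ell\sigma^2),|\nu|\big)$. We claim that, for $i=1,2$ and any constants $x_*$ and $\ell>0$,

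$$\mathbb E{\sum_{\rm ev}}'\,\mathbf 1\{|X_i-x_*|\le\ell\}\,\psi_\ell(\nu_i)\le CM, \tag{22}$$

$$\mathbb E{\sum_{\rm ev}}'\,\psi_M(a_y^2)\le CM. \tag{23}$$

We will use the following inequality, valid for weights $0\le k\le C$:

$$\mathbb E{\sum_{\rm ev}}'|\nu|k\le C\mathcal E+\Big(M\mathcal E\;\mathbb E\sum_{\rm ev}\sigma^2k^2\Big)^{1/2},\qquad\mathcal E=\mathbb E{\sum_{\rm ev}}'\psi_M(\nu). \tag{24}$$

It follows by separating the two branches of the minimum and applying Cauchy–Schwarz to the quadratic one.

Equation (22) is a version of Tanaka's local-time estimate [15]. The function $\phi(X)=\sqrt{\ell^2+(X-x_*)^2}$ is convex, with $|\phi'|\le1$. If $|X-x_*|\le\ell$, then $\phi(X+\xi\nu)$ exceeds its tangent approximation by at least $c\min(\xi^2\nu^2/\ell,|\xi\nu|)$. The less likely outcome has probability $1/|\xi|\le2\sigma^2$, so the mean excess is at least $c\,\psi_\ell(\nu)$.

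Summing over events, the left side of (22) is bounded by a constant times the sum of two terms. The first is $\mathbb E|X_i({\rm stop})-X_i({\rm start})|\le5r$. The second is the expected total variation of all contributions other than the noise, which for $i=1$ is at most $r$.

For $i=2$ this variation is at most $2r+2\mathbb E\sum'|\nu_1|k_y$. The case $i=1$, with $x_*=0$ and $\ell=M$, together with (24) and (15), bounds it by $CM$. This proves (22).

For (23), note that $a_y^2\le2|\nu_2|+4|u_yb_y|$, and that $b_y^2\le Mq_y$ before stopping. Hence $\psi_M(a_y^2)\le C\psi_M(\nu_2)+Cu_y^2k_y$, and (22) gives the claim.

***Scaling of the correlations. —*** We next show that the coarse-grained density $X_1/r$ must fluctuate when the resolution is refined.

Take a box with tent $h_{x,r}$ and duration $r/\lambda$, where $\lambda$ divides $r$. Its *child* has width $r'=r/\lambda$. The centre $z\in x+r'\mathbb Z$ of the child is drawn with probability $h_{x,r}(z)/\lambda$. Its starting time is uniform in the second quarter of the parent window. These choices are independent of each other and of the trajectory.

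A *cycle* is a chain of boxes $j=0,\dots,J$, each the child of the previous one, with centres $x_j$, widths $r_j$, durations $r_j/\lambda_j$ and leaks $D_j$. Given a large constant $\lambda_*$, fixed below, and an integer $\Lambda>\lambda_*$, we choose

$$\lambda_0=\lambda_1=\Lambda,\qquad\lambda_{j+1}=\lceil\lambda_j^{3/4}\rceil\quad(j\ge1).$$

The cycle ends at the first $J$ with $\lambda_J\le\lambda_*$. The windows are nested, and $r_0/r_J\le\Lambda^6$. Finally, draw a time $s^+$ uniformly in the second quarter of the last window.

Let $Y$ be $X_1/r_0$ for box $0$ at its start, and let $Y^+$ be $X_1/r_J$ for box $J$ at time $s^+$. Condition on box $0$ and on the history up to its start. We claim that, *if $r_J$ is large,*

$$\mathbb E\sqrt{Y^+}\le(1-c)\sqrt Y+C\sqrt\delta,\qquad\delta=\mathbb E\Big[\frac{D_0}{r_0}+\frac{D_1}{r_1}\Big]. \tag{25}$$

By (9), the mean of $h_{x_j,r_j}/r_j$ is $h_{x_0,r_0}/r_0$. By (21), both $Y^+$ and the starting value of $X_1/r_j$ in each box then have mean at most $Y+\delta$.

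Let $\epsilon$ be a small constant, chosen last, and put $\delta_0=\epsilon^3/27$. If $\delta\ge\delta_0Y$, then (25) follows from Jensen's inequality. Otherwise we rescale $\zeta$ so that $Y=1$ and $\delta<\delta_0$. Counting time from the start of box $0$, all boxes with $j\ge1$ then satisfy the hypotheses of (22) and (23).

*The leak stays small along the cycle.* Consider a box with $1\le j<J$, denoted by $(h,r,\lambda,D)$, and its child $(r',\lambda',D')$. Set $\beta=\lambda^{-1/16}$ and $M=r/\beta$. Let $\mathcal G$ be the case in which the parent is not stopped and the child centre obeys $h(z)\ge\beta$. The probability that $D\le r$ but $\mathcal G$ fails is at most $3\beta+2\beta$.

A given centre is drawn with probability at most $1/\lambda$. A given instant lies in the child window with probability at most $4/\lambda'$. Therefore

$$\mathbb E\Big[\frac{D'}{r'}\mathbf 1_{\mathcal G}\Big]\le\frac4{\lambda'r}\,\mathbb E\Big[{\sum_{\rm ev}}'u_y^2\tilde k_y+\frac1{r'}{\int}'ds\sum_z\sum_{|y-z|\le r'}u_y^2\Big].$$

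Here $\tilde k_y=\sum_zk_y(h_{z,r'})$, and $z$ runs over the centres with $h(z)\ge\beta$. Within distance $r'$ of these centres $h\ge\beta/2$. There are three contributions to the expectation on the right.

(i) The integral term is at most $6M/\beta$, since the parent window lasts $r'$.

(ii) For events with $h_y<\beta/4$, Eq. (8) gives $\tilde k_y\le32\beta^{-2}k_y(h)$. They contribute at most $32\beta^{-2}r$.

(iii) For the remaining events, $u_y^2\le16\beta^{-2}a_y^2$. By (10), $\tilde k_y\le12$. By (10) and (15), applied to $2\lambda+1$ tents of width $r'$, these events have $\mathbb E\sum\sigma^2\tilde k_y^2\le C\lambda$. By (23) and (24), they contribute at most $C\beta^{-2}M\sqrt\lambda$.

The right side is thus at most $C\beta^{-3}\sqrt\lambda/\lambda'\le C\beta$. Markov's inequality gives

$${\rm Prob}(D_j\le r_j,\ D_{j+1}>r_{j+1})\le C\lambda_j^{-1/16}. \tag{26}$$

Since $\lambda_{j+1}\le\lambda_j/2$, summing over $j$ gives ${\rm Prob}(D_J>r_J)\le\delta_0+C\lambda_*^{-1/16}$.

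*The vector $w$ stays close to the last box.* From now on $h$, $r$ and $X_i$ refer to box $J$. Let $B=\{y:|y-x_{J-1}|\le2r_{J-1}\}$. At time $s^+$,

$$\sum_{y\notin B}w_y^2\le4\Theta\|a\|^2,\qquad\Theta=\sum_{x:\,h_x>0}\ \sum_{y\notin B}P_{xy}^2.$$

A site lies in the support of $h$ with probability at most $2/\lambda_{J-1}$, and only if it lies in that of the parent tent. By (11) and (15),

$$\mathbb E\Theta\le\frac8{\lambda_*}\,\mathbb EV(h_{x_{J-1},2r_{J-1}})\le\frac C{\lambda_*}.$$

We now fix $\lambda_*$ so that $D_J>r$ and $\Theta>1/8$ each have probability at most $1/10$. Then $|B|\le5\lambda_*^{4/3}r\le Cr$, and $s^+$ has probability density at most $4\lambda_*/r$.

*The density in the last box cannot be constant.* Suppose that $\mathbb E\sqrt{Y^+}>1-\delta_0$. Then $\mathbb E(\sqrt{Y^+}-1)^2\le3\delta_0$. So $|X_1-r|\le\epsilon r$ at time $s^+$, except with probability $\epsilon$.

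Use the stopping rule with $M=30r$. Let $\mathcal A$ be the case in which the box is never stopped and, at time $s^+$, no event in $B$ would bring the leak above $r$. At most one event is ever refused, so by (4) the expected time during which such a site exists before stopping is at most $\tau$. Thus ${\rm Prob}(\mathcal A)\ge4/5-C/r\ge3/4$.

Apply (4) to the events in $B$ in (22), with $\ell=\epsilon r$. At time $s^+$ this gives

$$\mathbb E\big[\Psi\,\mathbf 1_{\mathcal A}\,\mathbf 1\{|X_i-x_*|\le\epsilon r\}\big]\le C,\qquad\Psi=\sum_{y\in B}\min\Big(\frac{\nu_i(y)^2}{\epsilon r},|\nu_i(y)|\Big).$$

Also $\sum_B|\nu_i|\le\Psi+\sqrt{|B|\epsilon r\Psi}$. Take $r\ge1/\epsilon$ and apply Markov's inequality to $\Psi>\epsilon^{-1/3}$. On $\mathcal A$, except with probability $C\epsilon^{1/3}$,

$$|X_i-x_*|\le\epsilon r\quad\Longrightarrow\quad\sum_{y\in B}|\nu_i(y)|\le C\epsilon^{1/3}r. \tag{27}$$

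Use (27) first for $X_1$, with $x_*=r$. Since $X_2=\sum_yh_y\nu_1(y)$, it follows that $|X_2|\le C\epsilon^{1/3}r$. Use it again for $X_2$, with $x_*=0$ and $\epsilon$ replaced by $C\epsilon^{1/3}$. We obtain $\sum_B|\nu_2|\le C\epsilon^{1/9}r$.

However, the two noises cannot both be small. By (19), $w_y^2\le2|\nu_2|+4|u_yb_y|$. If $w_y^2>4|\nu_2|$, multiplying by $|w_y|$ gives $|w_y|^3\le8|\nu_1b_y|$. Hölder's inequality and $\|b\|^2\le30r$ then yield

$$\sum_{y\in B}w_y^2\le4\sum_B|\nu_2|+4\Big(\sum_B|\nu_1|\Big)^{2/3}\|b\|^{2/3}\le C\epsilon^{1/9}r \tag{28}$$

on $\mathcal A$, except with probability $C\epsilon^{1/9}$.

On the other hand, (20) gives $\mathbb E[\mu(s^+)\mathbf 1_{\mathcal A}]\le4\lambda_*r$. With probability at least $11/20-\epsilon$, we therefore have at once $\mathcal A$, $\mu\le40\lambda_*r$, $\Theta\le1/8$ and $X_1\ge r/2$. In that case

$$\sum_{y\in B}w_y^2\ge\frac{\|a\|^2}2\ge\frac{X_1^2}{2\mu}\ge\frac r{320\lambda_*}.$$

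For small $\epsilon$ this contradicts (28). Hence $\mathbb E\sqrt{Y^+}\le1-\delta_0$, which proves (25).

*Iteration.* To prove (16), rescale $\zeta$ so that its square bracket equals one. If the bracket vanishes, so does the left side. By (4), $\int_0^T\sum_{\rm core}\mathbb Eu_y^4\le CRT$.

Set $\Lambda=\lceil e^{\sqrt{\ln T}}\rceil$. We may assume that $\Lambda$ is large, since otherwise Cauchy–Schwarz suffices. Run $N=\lfloor\sqrt{\ln T}/20\rfloor$ cycles, each starting from the last tent and the time $s^+$ of the previous one. Choose the final width to be $\Lambda$, so that the first is at most $\Lambda^{6N+1}\le\sqrt T$.

Draw the first centre uniformly in $[-R,R]$ and the first time uniformly in $[T/4,T/2]$. Every later pair of centre and time differs from these by an independent shift of at most $\sqrt T$ in each coordinate. Its probability density is thus at most $C/(RT)$. For a box of width $r$ and duration $r/\Lambda$ it follows that

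$$\mathbb E\frac Dr\le\frac C{\Lambda RT}\,\mathbb E\Big[\sum_{\rm ev}u_y^2\bar k_y+\int ds\sum_{|y|\le3R}u_y^2\Big],\qquad\bar k_y=\sum_{|z|\le2R}k_y(h_{z,r}), \tag{29}$$

with all times in $[T/4,T]$.

For $|y|\le3R$, apply (10) to each residue class of $z$ modulo $r$. This gives $\bar k_y^2\le18r\sum_{|z-y|<r}k_y(h_{z,r})^2$. For $|y|>3R$, Eq. (8) gives $\bar k_y\le12r\,k_y(h_{0,3R})$. By (15),

$$\mathbb E\sum_{\rm ev}\sigma^2\bar k_y^2\le CrR\,\frac Tr+Cr^2\frac RT\le CRT.$$

Cauchy–Schwarz in (29) now shows that $\mathbb E\delta\le C/\Lambda$ in every cycle.

Let $Y_0$ and $Y_N$ be the initial and final densities. The fourth-moment bound gives $\mathbb EY_0^2\le C$ and $\mathbb EY_N^2\le C$. Iterating (25),

$$\mathbb E\sqrt{Y_N}\le C(1-c)^N+C\Lambda^{-1/2}\le\eta(T).$$

By Hölder's inequality, $\mathbb EY_N\le(\mathbb E\sqrt{Y_N})^{2/3}(\mathbb EY_N^2)^{1/3}\le\eta(T)$.

Finally, $\mathbb EY_N$ is the mean of $u_y^2$ at a random space-time point. Its law has density at most $C/(RT)$, and is within $CT^{-1/2}$ in total variation of the uniform law on $[-R,R]\times[T/4,T/2]$. By Cauchy–Schwarz the two means differ by at most $CT^{-1/4}$. This proves (16).

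***Entanglement entropy. —*** We return to the ring, with definite initial occupations. Let $R$ be large and $L\ge16R$. Let $f_x$ equal $0$ for $|x|\le6R$ and $1$ for $|x|\ge7R$, with linear interpolation. Then $1-f$ is a profile of width $7R$. With $h=h_{0,R}$, define

$$G_R(t)=\mathbb E\sum_yh_yA_y=\mathbb E\,{\rm Cov}(h,1-f),\qquad A_y=\sum_xf_xP_{xy}^2. \tag{30}$$

Set $T=R^{1/10}$. Let $O$ be the corrected charge of $1-f$ and $\mathcal V$ its mean variance. Equation (13) and $|\langle\mathcal LO\rangle|\le C/R$ give

$$\mathbb E\big(\langle O\rangle_{t+T}-\langle O\rangle_t\big)^2\le\frac{2T}R\,\Xi(t),\qquad\Xi(t)=\frac RT\big[\mathcal V(t)-\mathcal V(t+T)\big]+C\ge1. \tag{31}$$

Since $0\le\mathcal V\le C$, the average of $\Xi$ over a time interval $I$ is at most $C(1+R/|I|)$.

*Turning distant sites into a reference.* We reorder the evolution on $[t,t+T]$, in the spirit of Ref. [16]. Fix the clocks, and represent each measurement by a unitary that copies $\hat n_y$ to a fresh record qubit.

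Let $m=\lceil T\rceil$ and divide the time interval into steps. In step $i$ the *cut* consists of the two bonds leaving $|y|\le z_i=5R+2mi$. The *buffer* consists of the sites with $\big||y|-z_i\big|\le m$. The step ends at the first event in its buffer, or after unit time, or at $t+T$.

Before that closing event, the evolution is $U_i^{\rm in}U_i^{\rm out}W_i$. The first two factors evolve the two sides of the cut separately. The third is generated by the cut bonds in the interaction picture. Let $\tilde W_i$ be obtained by computing this interaction picture with the uncut bonds of the buffer only. It is a real Gaussian unitary supported in the buffer.

No measurement acts in the buffer during this time. By Duhamel's formula, the error is therefore bounded by the commutator of the approximate generator with the bonds leaving the buffer. Since $\|K\|\le1$, the amplitude to hop $m-1$ sites in unit time is at most $e/(m-1)!$. Hence $\|W_i-\tilde W_i\|\le C/(m-1)!$. We absorb the closing event into $U_i^{\rm in}$ or $U_i^{\rm out}$, according to its site.

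The cuts move outwards, so $U_i^{\rm in}$ commutes with $U_{i'}^{\rm out}$ and $\tilde W_{i'}$ for $i'>i$. The approximate evolution thus splits into two time-ordered stages: first $\prod_iU_i^{\rm out}\tilde W_i$, then $\prod_iU_i^{\rm in}$.

Each step independently lasts at least $1/m$ with probability at least $e^{-6\gamma}$. So at most $\sqrt R$ steps are needed, except with probability $e^{-c\sqrt R}$; in the exceptional case we discard the later steps, and let the second stage continue with the last cut fixed. The first stage does not touch the core, and the second does not touch $|x|\ge6R$. Given the first stage and the clocks outside the core, the second stage is a local protocol with reference $|x|\ge6R$.

The exact and approximate unitaries differ in mean norm by at most $R^{-20}$. After the records are read, the joint states of records and chain differ in mean trace norm by at most $2R^{-20}$. The functions of the final state in (30) and (31) have size and trace-norm Lipschitz constant at most $CR^2$. Their averages therefore change by at most $CR^{-18}$, which is negligible below.

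*Decay of correlations.* In the second stage, $\langle1-f\rangle$ jumps by $\xi A_y$. Both $\langle O\rangle$ and the mean of its current part are martingales, since up to the conserved total charge they involve only reference sites. The expected sum of squared jumps is bounded by (31) for the former, and by $V(j)\le C/R$ for the latter. Hence

$$\mathbb E\sum_{\rm ev}\frac{A_y^2}{\sigma^2}\le C\,\Xi(t)\frac TR. \tag{32}$$

Take independent centred Gaussian $\zeta_x$ of variance $f_x$. Averaging over $\zeta$ turns $u_y^2$ into $A_y$ and $u_y^4$ into $3A_y^2$. By (16), (32) and Jensen's inequality, $\mathbb E\sum_yh_yA_y\le\eta(R)\sqrt{\Xi(t)}$ at some time of the second stage.

By (21), the later increase of this quantity is at most the mean leak of $h$. The first stage can only lower the mean variance of a core observable. So (14), applied to $h$ and $h^2$, gives $\mathbb E\sum_{\rm ev}\sigma^2k_y(h)^2\le C$. By (32), (4) and Cauchy–Schwarz, the mean leak is at most $C\sqrt{\Xi(t)T/R}$.

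We conclude that $G_R(t+T)\le\eta(R)\sqrt{\Xi(t)}$. For every interval $I\subset[R^{1/10},\infty)$ and every choice of origin,

$$\frac1{|I|}\int_IG_R(t)\,dt\le\eta(R)\Big(1+\frac R{|I|}\Big)^{1/2}. \tag{33}$$

*Removing the time average.* Let $R\le L/4$ be large. By (11),

$$V(h_{z,R})\le\sum_{|y-z|<R}\sum_x\min\Big(1,\frac{|x-y|^2}{R^2}\Big)P_{xy}^2.$$

Pairs with $|x-y|<16R^{1/4}$ contribute at most $CR^{-1/2}$. For the other pairs, the minimum is at most $C\sum_\rho(\rho/R)^2\,\mathbf 1\{|x-y|\ge8\rho\}$, where $\rho$ runs over powers of two in $[R^{1/4},R]$. Only $\rho\le L/16$ can contribute.

Cover the sites $y$ with at most $CR/\rho$ tents of width $\rho$. The mean of each resulting sum is bounded by a translate of $G_\rho$. Take $0<\varepsilon\le1$ and $t\ge\varepsilon R+R^{1/10}$. By (33), the average of $\mathbb EV(h_{z,R})$ over $[t-\varepsilon R,t]$ is at most $\eta(R)\varepsilon^{-1/2}$.

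By (13), the value at time $t$ is then at most $\eta(R)\varepsilon^{-1/2}+C\varepsilon$. For earlier $t$, Eq. (13) gives directly the bound $C(1+t)/R$. Choosing $\varepsilon=\min(1,\eta(R)^{2/3})$, we obtain

$$\mathbb EV(h_{z,R})\le\eta(R)\qquad\text{for all }t\ge0. \tag{34}$$

For small $R$ this holds because $V(h_{z,R})\le R$. By (11), the left side of (2) is at most $4\,\mathbb EV(h_{z,R})$, so (2) is proved.

*Summing over scales.* Let $\mathcal S$ be an interval and $P_{\mathcal S}$ the corresponding block of $P$. The EE is the sum of the binary entropies of the eigenvalues $\pi$ of $P_{\mathcal S}$. Each of them is at most $4\varphi(\pi(1-\pi))$, with $\varphi(s)=-s\ln s$. The diagonal entries of $P_{\mathcal S}(1-P_{\mathcal S})$ are $\alpha_y=\sum_{x\notin\mathcal S}P_{xy}^2$. By concavity,

$$S_l\le4\sum_{y\in\mathcal S}\varphi(\alpha_y).$$

For $R=2^i$, consider the at most $4R$ sites whose distance from the complement of $\mathcal S$ lies in $[2R,4R)$. A bounded number of applications of (2) gives $\sum\mathbb E\alpha_y\le\eta(R)$ over these sites. Also $\varphi(\alpha)\le2\alpha\ln R+R^{-2}$. Including the two endpoints of $\mathcal S$,

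$$\overline S_l(t)\le C+C\sum_{i\ge0}\Big(i\,e^{-c\sqrt i}+2^{-i}\Big)<\infty.$$

The right side is independent of $l$, $L$ and $t$. The series is of order $c^{-4}$, so the bound is polynomial in $\tau$ for $\tau\ge1$. This proves (1).

***Discussion and conclusion. —*** We have proved that the average EE of the monitored hopping chain is bounded at every nonzero measurement rate. The bound is uniform, so it holds for any order of the limits of long time, large subsystem and large ring. It excludes a logarithmic phase in this model, and shows that the logarithmic growth in time observed in Ref. [5] must saturate.

Three features of the model enter at identifiable points. Particle conservation gives the balance (13). One dimension gives $|B|\le Cr$, which makes the noise relevant on the time scale $r$ in (27). The reality of $P$ gives $|\nu_1|=|u_y||w_y|$, which is needed for (28). For complex $P$ the noise could be a pure change of phase, so odd rings and generic longer-range hopping require a further argument.

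Our estimates are not expected to be sharp. Field theory predicts exponential decay in (2) and a saturation value proportional to $\tau^2$ [6–8]. Proving these finer statements remains open.
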